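\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}
\newtheorem{cor}{Corollary}[section]
\newtheorem{lem}[cor]{Lemma}
\newtheorem{prop}[cor]{Proposition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\E}{\mathbb E}
\renewcommand{\P}{\mathbb P}
\newcommand{\1}{\mathbf 1}
\newcommand{\cK}{\mathcal K}
\newcommand{\cR}{\mathcal R}
\newcommand{\cF}{\mathcal F}
\newcommand{\cT}{\mathcal T}
\newcommand{\cU}{\mathcal U}
\newcommand{\eps}{\varepsilon}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\Ent}{Ent}
\DeclareMathOperator{\Var}{Var}

\begin{document}

\title[The discrepancy of Kronecker sequences]{A weak law and an Erd\H{o}s--Philipp law for the discrepancy of Kronecker sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

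\begin{abstract}
We find the asymptotic size of the discrepancy of a typical Kronecker sequence in every dimension $d\ge2$. Divided by $(\log N)^d\log\log N$, it converges in measure to an explicit constant, and its running maximum obeys a law of Erd\H{o}s--Philipp type. This extends Kesten's theorem of 1964 to all dimensions and sharpens a theorem of Beck. The role of the partial quotients is played by cusp excursions of the diagonal group on the space of lattices. For the deepest of these we prove a Fr\'echet law and an Erd\H{o}s--Philipp law. We also obtain Kesten's Cauchy law for every fixed box. The main new tool is an entropy argument which is available only in higher rank.
\end{abstract}

\maketitle

\section{Introduction and Statement of Results}

We determine the size of the discrepancy of a typical Kronecker sequence in dimension $d\ge2$ by studying the extreme values of the cusp excursions which govern it. Let $\T=\R/\Z$, and let $\P$ be Lebesgue measure on $\T^d$. For $\alpha\in\T^d$ and a box $B=\prod_j[x_j,y_j)\subset[0,1)^d$, put
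\[
\Delta(n,B):=\#\{1\le m\le n: m\alpha\in B\}-n|B|.
\]
The discrepancy and its running maximum are
\[
D_N:=\sup_B|\Delta(N,B)|,\qquad \overline D_N:=\max_{n\le N}D_n .
\]
For $k\in\Z^d\setminus\{0\}$ write $\ip k\alpha=p_k+\theta_k$, with $p_k\in\Z$ and $-1/2\le\theta_k<1/2$, and let $H(k):=\prod_j\max(1,|k_j|)$. We define the \emph{resonances} and their maxima by
\[
X_k:=\frac1{H(k)|\theta_k|},\qquad Y_N:=\max_{H(k)\le N}X_k .
\]
If no $k_j$ vanishes, then the diagonal subgroup of $\mathrm{SL}_{d+1}(\R)$ shrinks the vector $(k,\theta_k)$ to maximum norm $X_k^{-1/(d+1)}$. A large resonance is therefore a deep cusp excursion in the space of lattices. For $d=1$ these excursions correspond to the large partial quotients of $\alpha$, that is, to long cuspidal windings on the modular surface.

To describe the constants, let $e(y):=\exp(2\pi iy)$. For $\psi\in\T$ and $\xi,\eta\in\T^d$, set
\[
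F(\psi;\xi,\eta):=\sum_{m\ne0}\frac{e(m\psi)-1}{2\pi im}\prod_{j=1}^d\frac{e(-m\xi_j)-e(-m\eta_j)}{2\pi im},
\qquad \Phi(\psi):=\max_{\xi,\eta}|F(\psi;\xi,\eta)|.
\]
Further, let
\[
\kappa:=\frac{2^d}{d!\,\zeta(d+1)},\qquad
\Phi_*:=\frac2{\pi^{d+1}}\sum_{m\ge0}\frac{(-1)^{m(d+1)}}{(2m+1)^{d+1}} .
\]
Lemma \ref{lem:F} shows that $\Phi_*=\max\Phi$.

\begin{thm}[Weak law for the discrepancy]\label{thm:weak}
For every $d\ge2$ we have, in measure as $N\to\infty$,
\[
\frac{D_N}{(\log N)^d\log\log N}\longrightarrow\kappa\int_0^1\Phi(\psi)\,d\psi,
\qquad
\frac{\overline D_N}{(\log N)^d\log\log N}\longrightarrow\kappa\,\Phi_* .
\]
\end{thm}

For $d=2$ the second limit is $1/(8\zeta(3))$. For $d=1$ the formulae give $2/\pi^2$ and $3/\pi^2$, the limits found with continued fractions by Kesten \cite{Ke64} and by Schoissengeier \cite{Sch}.

In higher dimensions the basic result is due to Beck \cite{Beck}. For increasing positive $f$, he showed that $D_N\ll(\log N)^df(\log\log N)$ almost everywhere if and only if $\sum1/f(n)<\infty$. Related upper bounds for lattices were obtained by Skriganov \cite{Sk} and Bykovskii \cite{By}. Beck's lower bound concerns the rare $N$ at which one resonance is exceptionally large. To our knowledge, neither limit in Theorem \ref{thm:weak} was known to exist for any $d\ge2$. The next theorem shows that a single resonance is the only obstruction to a strong law.

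\begin{thm}[Erd\H{o}s--Philipp law for the discrepancy]\label{thm:EP}
For every $d\ge2$ and almost every $\alpha$ there are numbers $\vartheta_N\in[0,1]$ such that
\[
\overline D_N=(\kappa\Phi_*+o(1))(\log N)^d\log\log N+\vartheta_N\Phi_*Y_N .
\]
Moreover, almost everywhere,
\[
\liminf_{N\to\infty}\frac{\overline D_N}{(\log N)^d\log\log N}=\kappa\,\Phi_* .
\]
\end{thm}

The first formula has the shape of the theorem of Diamond and Vaaler \cite{DV} on sums of partial quotients. Its last term is described by the following analogue of the laws of Galambos \cite{Ga} and Philipp \cite{Ph}.

\begin{thm}[Fr\'echet law and Erd\H{o}s--Philipp law for maximal resonances]\label{thm:Fr}
Let $d\ge2$. For every probability measure $\nu$ absolutely continuous with respect to $\P$ and every $s>0$,
\[
\lim_{N\to\infty}\nu\bigl(Y_N\le s(\log N)^d\bigr)=\exp(-\kappa/s).
\]
Moreover, almost everywhere,
\[
\liminf_{N\to\infty}\frac{Y_N\log\log\log N}{(\log N)^d}=\kappa .
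\]
\end{thm}

Our starting point was the paper \cite{JKS} of Jaerisch, Kesseb\"ohmer and Stratmann, who proved such a pair of laws for the cuspidal windings on essentially free hyperbolic surfaces. Later results in rank one include \cite{DFL,GO,KLL}. For diagonal actions in higher rank, Kleinbock and Margulis \cite{KM} proved logarithm laws, and extreme value laws along sparse sets of times are given in \cite{Ki,BG}. The closest result is that of Dolgopyat and Fayad \cite{DF}. They obtain a Poisson law for the resonances after the coordinates of $k$ have been subjected to an additional random linear change. We do not need this extra randomness, and this also gives the following theorem.

\begin{thm}[Cauchy law for a fixed box]\label{thm:C}
Let $d\ge2$ and $B=\prod_j[0,u_j)$, with $0<u_j<1$. If $(\alpha,x)$ is uniformly distributed on $\T^d\times\T^d$, then
\[
\frac{\#\{1\le m\le N:x+m\alpha\in B\}-N|B|}{(\log N)^d}
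\]
converges in distribution to a centred Cauchy law with scale parameter $\sigma(B)>0$, given by \eqref{eq:sigma}.
\end{thm}

For $d=1$ this is due to Kesten \cite{Ke60}. For $d\ge2$, the Cauchy law of \cite{DF} is for a box which has random side lengths and is tilted at random.

We also record some consequences of Khintchine type. The last one explains why Theorem \ref{thm:EP} concerns the running maximum.

\begin{cor}\label{cor}
For $d\ge2$ we have almost everywhere
\[
\lim_{N\to\infty}\frac{\log Y_N}{\log\log N}=\lim_{N\to\infty}\frac{\log\overline D_N}{\log\log N}=d,
\qquad
\liminf_{N\to\infty}\frac{D_N}{(\log N)^d\log\log N}=0 .
\]
\end{cor}

Let us explain what changes in higher rank. Put $L\approx\log N$. The resonances in each dyadic range between $1$ and $L^d$ have a sum of order $L^d$. For $d=1$ one can choose the interval so that all of them contribute with the same sign. For $d\ge2$ this remains possible above $L^{d-1}$. We prove that those below $L^{d-1}$ cancel \emph{for all boxes simultaneously}. Thus the triangle inequality overestimates the constant by a factor $d$.

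To prove the cancellation we adapt the entropy decrement argument of Tao \cite{Tao}. It can be read as a finite version of the use of the Abramov--Rokhlin formula in the work of Einsiedler and Lindenstrauss on joinings \cite{EL}. No measure classification is required.

Section 2 contains the moment estimates, the cancellation result and a Poisson approximation. The theorems and the corollary are deduced in Section 3.

\begin{rem}
We treat only boxes parallel to the axes, and we give no rate of convergence in Theorems \ref{thm:weak} and \ref{thm:EP}. The fluctuations of $D_N$ on the scale $(\log N)^d$ remain open.
\end{rem}

\section{Preliminaries}

Section 2.1 gives first and second moments of the resonances, and Section 2.2 expresses the discrepancy in terms of them. Section 2.3 is the core of the paper and proves that the small resonances cancel. Section 2.4 shows that the largest ones behave like a Poisson process.

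Throughout, $d\ge2$, $L$ is a large integer and $\lambda:=\log L$. Implied constants depend only on $d$, unless indicated otherwise. We identify $\T^d$ with $[0,1)^d$ and discard the null set on which some $\theta_k$ is rational. The distance to the nearest integer is written $\|\cdot\|$.

\subsection{Resonances}

Call $k\ne0$ \emph{regular} if no $k_j$ vanishes, and \emph{singular} otherwise. Let $\cK(N)$ be the set of regular $k$ with $k_1>0$ and $H(k)\le N$. Put $g(k):=\gcd(k_1,\dots,k_d)$ and $\rho(k):=\varphi(g(k))/g(k)$, where $\varphi$ is Euler's function.

A regular $k$ is \emph{reduced} (for $\alpha$) if $k_1>0$ and $\gcd(g(k),p_k)=1$. The \emph{harmonics} of a reduced $k$ are the vectors $mk$ with $m\in\Z$ and $0<|m\theta_k|<1/2$. They satisfy $\theta_{mk}=m\theta_k$ and $X_{mk}=|m|^{-d-1}X_k$. Every regular vector is a harmonic of exactly one reduced vector.

A \emph{cell} is the set of regular $k$ with prescribed values of $\lfloor\log_2|k_j|\rfloor$, $1\le j\le d$. The sum of $1/H(k)$ over a cell is $O(1)$. Its sum over the singular $k$ with $\|k\|_\infty\le2^L$ is $O(L^{d-1})$.

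\begin{lem}\label{lem:mom}
Let $A,A'\ge1$.
\begin{enumerate}
\item[(a)] Each $\theta_k$ is uniformly distributed, so that $\P(X_k\ge A)\le2/(AH(k))$. For $k\in\cK(N)$, the event that $k$ is reduced is independent of $\theta_k$ and has probability $\rho(k)$. Moreover,
\[
\sum_{k\in\cK(N)}\frac{\rho(k)}{H(k)}=\frac\kappa2(\log N)^d+O\bigl((\log N)^{d-1}\bigr).
\]
\item[(b)] For $k\ne k'$, the probability that both are reduced, $X_k\ge A$ and $X_{k'}\ge A'$ is $O(1/(AA'H(k)H(k')))$.
\item[(c)] Let $k$ range over a union of $n$ cells, and let $h_k$ be a function of $\ip{k/g(k)}\alpha\bmod1$ with $|h_k|\le\1_{\{X_k\ge A\}}$. Then $\E\sum|h_k|\ll n/A$ and $\Var\sum h_k\ll n/A$.
\end{enumerate}
\end{lem}

\begin{proof}
The variable $\ip{k/g(k)}\alpha$ is uniform on $\T$. Hence $\theta_k$ and $p_k\bmod g(k)$ are uniform and independent. M\"obius inversion gives, for $z\in\T^d$,
\begin{equation}\label{eq:mob}
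\sum_{k\in\cK(N)}\frac{\rho(k)e(\ip kz)}{H(k)}=\sum_{q\ge1}\frac{\mu(q)}{q^{d+1}}\sum_{k\in\cK(N/q^d)}\frac{e(\ip k{qz})}{H(k)} .
\end{equation}
For $T\ge1$ we have $\sum_{\cK(T)}1/H(k)=2^{d-1}(\log T)^d/d!+O((1+\log T)^{d-1})$. The case $z=0$ now proves (a).

If $k$ and $k'$ are not parallel, then $\ip{k/g(k)}\alpha$ and $\ip{k'/g(k')}\alpha$ are independent modulo $1$. For parallel vectors we use the classical overlap estimate
\begin{equation}\label{eq:overlap}
\bigl|\{y\in\T:\|gy\|\le\delta,\ \|g'y\|\le\delta'\}\bigr|\ll\delta\delta'+\gcd(g,g')\,\delta'/g' .
\end{equation}
To see it, note that the differences $p/g-p'/g'$ are multiples of $\gcd(g,g')/(gg')$, each occurring $\gcd(g,g')$ times modulo $1$. Only differences of size at most $2\max(\delta/g,\delta'/g')$ matter, and each such pair contributes at most $2\min(\delta/g,\delta'/g')$. The second term of \eqref{eq:overlap} comes from the difference $0$. This does not occur for fractions in lowest terms with $g\ne g'$, which proves (b).

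For (c), fix $k'$ and sum \eqref{eq:overlap} over the parallel $k$ with $g(k)\le g(k')$, taking $\delta=1/(AH(k))\le g(k)^{-2}$. The result is $O(\tau(g(k'))/(AH(k')))$, where $\tau$ counts divisors. The sum of $\tau(g(k'))/H(k')$ over a cell is $\ll\sum_qq^{-d}\ll1$.
\end{proof}

\subsection{A Truncated Fourier Expansion}

The function $F$ is real, and it is Lipschitz because $d\ge2$. It changes sign when $\xi_1$ and $\eta_1$ are exchanged. Also, $\Phi$ is Lipschitz and $\Phi(0)=0$.

\begin{lem}\label{lem:F}
We have $\max\Phi=\Phi_*$.
\end{lem}

\begin{proof}
Favard's inequality \cite{Fa} states that if $f$ has mean zero on $\T$ and $f^{(d-1)}$ is absolutely continuous, then
\[
\|f\|_\infty\le\frac{K_d}{(2\pi)^d}\|f^{(d)}\|_\infty,\qquad K_d:=\frac4\pi\sum_{m\ge0}\frac{(-1)^{m(d+1)}}{(2m+1)^{d+1}} .
\]
Let $f(y)$ be the series for $F$ with its $m$-th term multiplied by $e(my)$. Then $f^{(d)}$ is a signed sum of $2^d$ indicator functions of arcs, half of them with each sign. So $|F|\le2^{d-1}K_d(2\pi)^{-d}=\Phi_*$. Direct substitution gives equality for $\psi=1/2$, $\eta_j=\xi_j+1/2$ and $\sum\xi_j=-(d+1)/4$.
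\end{proof}

Fix a smooth even function $\beta$, non-increasing on $[0,\infty)$, equal to $1$ on $[-1/4,1/4]$ and supported in $(-1/2,1/2)$. Put $\gamma(y):=\beta(y)-\beta(2y)$, $\beta_0:=\beta$ and $\beta_t(y):=\gamma(2^{-t}y)$ for $t\ge1$. For $t\in\Z_{\ge0}^d$ let $|t|:=\sum t_j$ and $\beta_t(k):=\prod\beta_{t_j}(k_j)$. These functions form a partition of unity. If $\beta_t(k)\ne0$, then $k_j=0$ when $t_j=0$, and $2^{t_j-3}<|k_j|<2^{t_j-1}$ otherwise. In particular, $8^{-d}2^{|t|}\le H(k)\le2^{|t|}$.

The following dyadic smoothing is in the spirit of \cite{Sk}.

\begin{lem}\label{lem:exp}
For all boxes $B$ and all $n\le2^L$,
\begin{align*}
\Delta(n,B)={}&\sum_{|t|<L}\sum_{k\ne0}\widehat{\1_B}(k)\,\beta_t(k)\,\beta(2^{|t|}\theta_k)\frac{e(n\theta_k)-1}{2\pi i\theta_k}\\
&+O\Bigl(L^d+\sum_{\|k\|_\infty\le2^L,\ X_k\ge1}(1+\log X_k)^d\Bigr).
\end{align*}
\end{lem}

\begin{proof}
For a side $I$ of $B$ and $0\le t<L$, let $f_t$ be the function on $\T$ with Fourier coefficients $\widehat{\1_I}\,\beta_t$. Put $f_L:=\1_I-\sum_{t<L}f_t$. For $t<L$, the sum $f_0+\dots+f_t$ is the convolution of $\1_I$ with a Schwartz kernel of integral $1$ and width $2^{-t}$. Hence, for $0\le t\le L$,
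\[
|f_t(y)|\ll\sum_z(1+2^t\|y-z\|)^{-2},
\]
where $z$ runs over the two endpoints of $I$. Taking tensor products, we obtain $\1_B=\sum_tf_t$, with $t\in\{0,\dots,L\}^d$.

With $\chi:=\1_{(0,n]}$, the number of visits to $B$ is $\sum_t\sum_{m\in\Z}\chi(m)f_t(m\alpha)$. Write $T=2^{|t|}$. If $|t|<L$, replace $\chi$ by the function with Fourier transform $\widehat\chi(\theta)\beta(T\theta)$. If $|t|\ge L$, replace $\chi$ by $0$. By Poisson summation in $m$, the result is $n|B|$ plus the main term of the lemma.

In both cases $\chi(m)$ has changed by $\ll\sum_{m_0\in\{0,n\}}(1+|m-m_0|/T)^{-2}$. Choose $\Omega(y)\asymp(1+|y|)^{-2}$ with $\widehat\Omega$ supported in $(-1/2,1/2)$; the convolution of $(1+|y|)^{-2}$ with a Fej\'er kernel will do. The error for a given $t$ is bounded by $O(1)$ expressions of the form
\[
\sum_{m\in\Z}\Omega\Bigl(\frac{m-m_0}T\Bigr)\prod_{j=1}^d\sum_{l\in\Z}\Omega\bigl(2^{t_j}(m\alpha_j-z_j-l)\bigr).
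\]
By Poisson summation, each of them is
\[
\ll1+\#\{k\ne0:|k_j|\le2^{t_j}\text{ for all }j,\ |\theta_k|\le2^{-|t|}\}.
\]
A given $k$ is counted only if $X_k\ge1$, and then for $O((1+\log X_k)^d)$ values of $t$.
\end{proof}

\subsection{Entropy and Uniform Cancellation}

Let $\cT:=\{t\in\Z^d_{\ge1}:|t|<L\}$. For an integer $a\ge0$ and $x\in\T^d$, put
\[
S_a(\alpha,x):=\sum_{t\in\cT}\sum_kc_{t,k}(\alpha)\,e(\ip kx),\qquad
c_{t,k}(\alpha):=\frac{\beta_t(k)\,\gamma(2^{|t|+a}\theta_k)}{k_1\cdots k_d\,\theta_k},
\]
where $k$ runs over the regular vectors. This sum collects the resonances of size about $2^a$. The sum of the moduli of its terms is typically of order $L^d$.

\begin{prop}\label{prop:cancel}
Let $\eps>0$. If $L$ is large enough and $2^a\le L^{d-1}\lambda^{-10}$, then
\[
\P\Bigl(\sup_x|S_a(\alpha,x)|>\eps L^d\Bigr)\le\lambda^{-3}.
\]
\end{prop}

The idea is as follows. Put
\[
\ell(t):=2t_1+t_2+\dots+t_d,\qquad v:=(1,-2,0,\dots,0).
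\]
The sign of $c_{t,k}$ is decided by the binary digits of $\alpha_1$ near position $\ell(t)+a$. A bad point $x$ must therefore carry information about these digits. Since $\ell(v)=0$, it carries information about the \emph{same} digits all along a line in direction $v$. This redundancy lowers an entropy at every scale, which cannot go on indefinitely.

\begin{proof}
Put $A:=2^a$ and suppose that the probability exceeds $\lambda^{-3}$. Let $w$ and $M$ be large integers, to be chosen at the end, and let $L$ be large in terms of them. Implied constants do not depend on $\eps$, $w$ or $M$.

\smallskip
\noindent\emph{Step 1: Coding the bad point.}
For $t\in\mathcal C:=\{0,\dots,2L\}^d$, consider the unimodular lattice
\[
\Lambda_t(\alpha):=\bigl\{\bigl(2^{-|t|}n,\,2^{t_1}(n\alpha_1+m_1),\dots,2^{t_d}(n\alpha_d+m_d)\bigr):n,m_j\in\Z\bigr\}.
\]
A non-zero vector of maximum norm at most $1/L$ has $n\ne0$. Summing over $n$ shows that such a vector exists with probability $O(L^{-d-1})$. So, outside a set of measure $O(1/L)$, none of the lattices $\Lambda_t(\alpha)$ contains one.

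Hence there are a set $E$ of such $\alpha$, with $\P(E)\gg\lambda^{-3}$, and a measurable map $\alpha\mapsto x(\alpha)$ on $E$ such that $S_a(\alpha,x(\alpha))$ has modulus greater than $\eps L^d$ and lies in a fixed quadrant of $\mathbb C$. With $Q:=\P(\,\cdot\mid E)$, we have
\begin{equation}\label{eq:bad}
|\E_QS_a(\alpha,x(\alpha))|\ge\eps L^d/2 .
\end{equation}

For $\alpha\in E$, Minkowski's second theorem shows that $\Lambda_t(\alpha)$ has covering radius $O(L^d)$. For each $t\in\mathcal C$ we can thus choose, measurably, $n\in\Z$ and $y\in\R^d$ such that
\[
x(\alpha)\equiv n\alpha+y\pmod{\Z^d},\qquad (2^{-|t|}n,2^{t_1}y_1,\dots,2^{t_d}y_d)=O(L^d).
\]
Let $C(t)$ be the last vector, rounded down to $L^{-4}\Z^{d+1}$. This random variable takes $L^{O(1)}$ values. For $t\in\Z^d\setminus\mathcal C$, let $C(t)$ be a constant symbol.

Put $h:=\lceil\log_2L\rceil$ and $R_i:=M^ih\lfloor L/(hM^M)\rfloor$ for $0\le i\le M$. For $R$ among these numbers and $b\in\Z^d$, define the word
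\[
W(b,R):=\bigl(C(b+ihv)\bigr)_{0\le i<R/h}.
\]
Call $b$ \emph{admissible} if all these points $b+ihv$ lie in $\mathcal C$. Finally, let
\[
\cU:=\{u\in\Z^d:R/4\le u_1\le R/2,\ -R/(4d)\le u_j\le0\text{ for }j\ge2\}.
\]

\smallskip
\noindent\emph{Step 2: The word determines the phases.}
Let $b$ be admissible. Suppose that $\alpha,\alpha'\in E$ have the same word $W(b,R)$, that $\alpha_j=\alpha_j'$ for $j\ge2$, and that $|\alpha_1-\alpha_1'|\le2^{-\ell(b)-R/8}$. We claim that
\begin{equation}\label{eq:phase}
\|\ip k{x(\alpha)-x(\alpha')}\|\ll L^{-4}\quad\text{if }t\in\cT\cap(b+\cU)\text{ and }c_{t,k}(\alpha)\ne0 .
\end{equation}

At a point $r=b+ihv$ of the word, let $(n,y)$ and $(n',y')$ be the choices made for $\alpha$ and $\alpha'$. Put $m:=n-n'$ and $z:=y-y'+n'(\alpha-\alpha')$. Since $\ell(r)=\ell(b)$, we have $|n'(\alpha_1-\alpha_1')|\ll L^d2^{-r_1-R/8}$. Therefore
\[
x(\alpha)-x(\alpha')\equiv m\alpha+z,\qquad |m|\ll L^{-4}2^{|r|},\qquad|z_j|\ll L^{-4}2^{-r_j}.
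\]
Subtracting the representations at $r$ and at $r+hv$ gives a vector of $\Lambda_r(\alpha)$ of norm $\ll L^{-4}2^{2h}\ll L^{-2}$. This vector must be zero. So $(m,z)$ is the same at all points of the word.

Using the last point for $z_1$ and the first point for the other coordinates, we obtain
\[
|m|\ll L^{-4}2^{|b|},\qquad|z_1|\ll L^{-4}2^{-b_1-R/2},\qquad|z_j|\ll L^{-4}2^{-b_j}\quad(j\ge2).
\]
For $t$ and $k$ as in \eqref{eq:phase} we have $|\theta_k(\alpha)|\le2^{-|t|}\le2^{-|b|}$, as well as $|k_1|\le2^{b_1+R/2}$ and $|k_j|\le2^{b_j}$ for $j\ge2$. Since $\ip k{x(\alpha)-x(\alpha')}\equiv m\theta_k(\alpha)+\ip kz$, the claim follows.

\smallskip
\noindent\emph{Step 3: The entropy decrement.}
Let $\cF_s$ be the $\sigma$-algebra generated by $\alpha_2,\dots,\alpha_d$ and the first $s$ binary digits of $\alpha_1$. Write $\Ent$ for Shannon entropy with respect to $Q$, in bits. Put
\[
G(b,R):=\Ent(W(b,R)\mid\cF_{\ell(b)}),\qquad
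I(b,R):=G(b,R)-\Ent(W(b,R)\mid\cF_{\ell(b)+2R}).
\]
If no point of the word lies in $\mathcal C$, both are taken to be zero. This is so for all but $O(L^d)$ values of $b$. We always have $0\le I(b,R)\le G(b,R)\ll R$.

The word $W(b,MR)$ is the concatenation of the words $W(b+iRv,R)$, $0\le i<M$, and $\ell(b+iRv)=\ell(b)$. Revealing $2R$ digits costs at most $2R$ bits. Hence
\[
G(b,MR)\le2R+\sum_{i=0}^{M-1}\bigl(G(b+iRv,R)-I(b+iRv,R)\bigr).
\]
Sum this over the $O(L^d)$ relevant $b$. The bounded non-negative quantity $G(R):=(RL^d)^{-1}\sum_bG(b,R)$ then satisfies
\[
G(MR)\le G(R)-\frac1{RL^d}\sum_bI(b,R)+O(1/M).
\]
Adding these inequalities for $R=R_0,\dots,R_{M-1}$, we find a value $R$ with
\begin{equation}\label{eq:info}
\sum_bI(b,R)\ll RL^d/M,\qquad L/(2M^M)\le R\le L/M .
\end{equation}
We fix this $R$.

For admissible $b$ and $\ell(b)+w\le s\le\ell(b)+2R-w$, let $\mathcal H_{b,s}$ be generated by $\cF_{s-w}$ and $W(b,R)$. Let $\delta(b,s)$ be $2w$ minus the conditional entropy, given $\mathcal H_{b,s}$, of the digits of $\alpha_1$ in positions $s-w+1,\dots,s+w$. By the chain rule, $\delta(b,s)$ is the sum over these positions $i$ of the non-negative numbers
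\[
1-\Ent\bigl(i\text{-th digit}\mid\cF_{i-1},W(b,R)\bigr).
\]
Let $\mathbf d$ be the block of digits in positions $\ell(b)<i\le\ell(b)+2R$. The sum of the same numbers over all these positions equals
\[
I(b,R)+2R-\Ent(\mathbf d\mid\cF_{\ell(b)}).
\]
Under $\P$, the block $\mathbf d$ is uniform and independent of $\cF_{\ell(b)}$. So $2R-\Ent(\mathbf d\mid\cF_{\ell(b)})$ is at most the relative entropy of $Q$ with respect to $\P$, which is $\log_2(1/\P(E))\ll\log\lambda$. Each position is used by at most $2w$ values of $s$, and \eqref{eq:info} gives
\begin{equation}\label{eq:def}
\sum_{b,s}\delta(b,s)\ll wRL^d/M .
\end{equation}

\smallskip
\noindent\emph{Step 4: Cancellation.}
Let $\cT(b,s):=\{t\in\cT\cap(b+\cU):\ell(t)+a=s\}$. This set has $O(R^{d-1})$ elements. Let $Z_{b,s}$ be the part of $S_a(\alpha,x(\alpha))$ with $t\in\cT(b,s)$. Then
\begin{equation}\label{eq:avg}
S_a(\alpha,x(\alpha))=\frac1{\#\cU}\sum_{b,s}Z_{b,s},\qquad\#\cU\asymp R^d .
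\end{equation}
Only $O(L^d)$ values of $b$ occur, and for each of them $R/4\le s-\ell(b)\le R+a$. Such a $b$ is admissible unless $b_1<0$ or $b_2<2R$. This excludes $O(RL^{d-1})=O(L^d/M)$ values.

Fix $(b,s)$, and let $J$ be the dyadic interval of length $2^{w-s}$ containing $\alpha_1$. Consider the pairs $(t,k)$ with $t\in\cT(b,s)$ and $\beta_t(k)\ne0$. Let $U(\alpha)$ be $A$ times the number of these pairs with $|\theta_k|\le2^{-|t|-a}$. Let $V$ be $A$ times the largest number of pairs with $|\theta_k|\le2^{-|t|-a-1}$ that occurs as $\alpha_1$ runs through $\overline J$. Then $V$ is $\cF_{s-w}$-measurable. As $|k_1|2^{-s}<2^{-|t|-a-1}$, we have
\[
V\le\max_{|i|\le2^w}U(\alpha_1+i2^{-s},\alpha_2,\dots,\alpha_d).
\]
Lemma \ref{lem:mom}(c) gives $\E U\ll R^{d-1}$ and $\Var U\ll AR^{d-1}$. Since $\P$ is translation invariant,
\begin{equation}\label{eq:V}
\|V\|_{L^2(Q)}\ll R^{d-1}+\bigl(2^w\lambda^3AR^{d-1}\bigr)^{1/2}\ll R^{d-1}.
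\end{equation}
This is where the threshold $L^{d-1}$ for $A$ is needed. Since $|c_{t,k}|\ll A$, we also have $|Z_{b,s}|\ll V$.

Now let $b$ be admissible. In $Z_{b,s}$, replace each $e(\ip k{x(\alpha)})$ by its conditional $Q$-expectation given $\mathcal H_{b,s}$, and call the result $\Psi$. By \eqref{eq:phase}, we have $Z_{b,s}=\Psi+O(L^{-4}V)$.

On an atom of $\mathcal H_{b,s}$, the formula for $\Psi$ defines a function of $\alpha_1$ on all of $J$, with $|\Psi|\ll V$ and $|\Psi'|\ll2^sV$. The set of $\alpha_1$ with $|\theta_k|\le2^{-|t|-a-1}$ is a union of intervals of length $O(2^{-s})$. On each of them $c_{t,k}$ has integral zero, because it is odd in $\theta_k$. Only intervals containing an endpoint of $J$ can therefore contribute to $\int_J\Psi$. Hence the Lebesgue mean of $\Psi$ over $J$ is $O(2^{-w}V)$.

Divide $J$ into $2^{2w}$ equal parts. On each part, $\Psi$ varies by $O(2^{-w}V)$. By Pinsker's inequality, the total variation distance between the uniform law and the conditional law of the part containing $\alpha_1$ has mean square $O(\delta(b,s))$. By \eqref{eq:V} and the Cauchy--Schwarz inequality,
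\[
|\E_QZ_{b,s}|\ll R^{d-1}\bigl(2^{-w}+\delta(b,s)^{1/2}\bigr).
\]
For inadmissible $b$ we use $|\E_QZ_{b,s}|\ll R^{d-1}$. There are $O(RL^d)$ pairs $(b,s)$, so \eqref{eq:def} and \eqref{eq:avg} yield
\[
|\E_QS_a(\alpha,x(\alpha))|\ll L^d\bigl(2^{-w}+(w/M)^{1/2}\bigr).
\]
If first $w$ and then $M$ is chosen large in terms of $\eps$, this contradicts \eqref{eq:bad}.
\end{proof}

\subsection{Extreme Value Theory}

The next proposition takes the place of the mixing conditions used in \cite{JKS}. Its proof combines Lindeberg's replacement method with an average over shifts which affect only the most rapidly varying factor. The second device also underlies \cite{BEG}.

\begin{prop}\label{prop:Poi}
Let $L=\lceil\log_2N\rceil$ and $L^{d-1/10}\le A\le L^{d+1}$. For $k\in\cK(N)$, let $f_k:\R\times\T\to\mathbb C$ be $L$-Lipschitz and supported in $[-1,1]\times\T$, with $|1+f_k|\le1$. Put
\[
h_k:=\1_{\{k\text{ reduced}\}}\,f_k(AH(k)\theta_k,N\theta_k).
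\]
Let $s_0\ge0$, and let $E$ be an event such that translating $\alpha_1$ by any $\tau$ changes $\1_E$ by at most $2^{s_0}|\tau|$ in $L^1$. Then
\[
\E\Bigl[\1_E\prod_k(1+h_k)\Bigr]=\P(E)\exp\Bigl(\sum_k\frac{\rho(k)}{AH(k)}\iint f_k\Bigr)+O\bigl(L^{-1/2}+s_0^d/A\bigr).
\]
\end{prop}

\begin{proof}
Let $w:=\lceil10d\log_2L\rceil$ and $\delta:=L^{d-1}/A\le L^{-9/10}$. Discarding the $k$ with $H(k)<2^{s_0+2w}$ or $H(k)>2^{-2w}N$ changes both sides by $O((s_0+w)^d/A+w\delta)$, which is acceptable.

Define $\bar h_k$ like $h_k$, with $f_k$ averaged over its second variable. Then $\E\bar h_k$ is the $k$-th term in the exponent. Put $s_k:=\lfloor\log_2(k_1H(k))\rfloor$ and $s_k':=\lfloor\log_2(k_1N)\rfloor$, so that $s_0+2w-1<s_k<s_k'\le2L$. Let
\[
h_k^s:=\begin{cases}h_k&\text{if }s\ge s_k',\\ \bar h_k&\text{if }s_k\le s<s_k',\\ \E\bar h_k&\text{if }s<s_k,\end{cases}
\qquad\Pi_s:=\1_E\prod_k(1+h^s_k).
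\]
All factors have modulus at most $1$. The left side of the assertion is $\E\Pi_{2L}$, and the main term is $\E\Pi_0+O(A^{-2})$. It suffices to show that $|\E(\Pi_s-\Pi_{s-1})|\ll w\delta^2+L^{-2}$.

Let $\cK_s$ consist of the $k$ with $s\in\{s_k,s_k'\}$. It meets $O(L^{d-1})$ cells, and we may assume that it is not empty. Put $Z:=\sum_{k\in\cK_s}(h_k^s-h_k^{s-1})$. Let $\Pi'$ be $\Pi_s$ without the factors from $\cK_{s-2w}\cup\dots\cup\cK_s$. Change the factors one at a time, and use that $|h_k^s|$ is bounded by a constant times $\1_{\{k\text{ reduced},\,X_k\ge A\}}+1/(AH(k))$. Lemma \ref{lem:mom}(b) then gives
\[
\E|\Pi_s-\Pi_{s-1}-\Pi'Z|\ll w\delta^2,\qquad\|Z\|_2\ll1 .
\]

Translate $\alpha_1$ by $\tau\in[0,2^{w-s}]$. In each non-constant factor of $\Pi'$, the arguments on which it depends move by $O(A2^{-w})$. So this factor changes by $O(L2^{-w}/H(k))$ in $L^1$. Also, $\1_E$ changes by $O(2^{-w})$. Thus $\Pi'$ changes by $O(L^{-2})$ in $L^2$. Writing a tilde for the average over these translations, we obtain
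\[
|\E\,\Pi'Z|\le\|\widetilde Z\|_1+O(L^{-2}).
\]

If $s=s_k'$, then $N\theta_k$ sweeps out an interval of length at least $2^w$, while $AH(k)\theta_k$ moves by $O(A2^{-w})$. The average of $h_k-\bar h_k$ therefore has $L^1$-norm $O(L2^{-w}/H(k))$. These terms contribute $O(L^{-2})$ in total.

If $s=s_k$, then $\theta_k$ sweeps out an arc of length $\asymp2^w/H(k)$. So the average of $\bar h_k$ is uniformly $O(2^{-w})$, and its variance is $O(2^{-w}/H(k))$. The averages for non-parallel $k$ are pairwise independent, and at most $2g(k)$ vectors parallel to $k$ have the same value of $s_k$. The sum of these centred terms thus has variance
\[
\ll2^{-w}\sum_{k\in\cK(N)}\frac{g(k)}{H(k)}\ll2^{-w}L^{d+1}\ll L^{-4}.\qedhere
\]
\end{proof}

\section{Proofs of the Main Results}

For $k\in\Z^d$ and $x\in\T^d$ we write $kx:=(k_1x_1,\dots,k_dx_d)$.

\begin{proof}[Proof of Theorems \ref{thm:weak} and \ref{thm:EP}]
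Fix $\eps>0$ and let $L$ be large. Let $A_0$ be the largest power of $2$ not exceeding $L^{d-1}\lambda^{-10}$, and put
\[
A_1:=L^{d-1}\lambda^{10},\qquad A_2:=L^d\lambda^{3/4},\qquad A_3:=L^d\lambda^2 .
\]
Let $\cR$ be the set of reduced $k\in\cK(2^L)$ with $X_k\ge A_1$. Call $k\in\cR$ \emph{isolated} if $\min_j|k_j|\ge L$ and $H(k)\le2^LL^{-d-2}$, and if for every other $k'\in\cR$ none of the ratios $|k_j'/k_j|$ and $H(k')/H(k)$ lies in $[L^{-d-2},L^{d+2}]$. Let $\cR'$ be the set of isolated vectors. The argument rests on three claims.

\begin{description}
\item[Claim 1] Outside an event of probability $O(\lambda^{-2})$, we have $\sum_{\cR}X_k\ll L^d\lambda^4$ and $\sum_{\cR\setminus\cR'}X_k\le L^d$. Moreover, for all $n\le2^L$ and all $B=\prod[x_j,y_j)$,
\[
\Delta(n,B)=\sum_{k\in\cR'}\frac{F(n\theta_k;kx,ky)}{k_1\cdots k_d\,\theta_k}+O(\eps L^d\lambda).
\]
\item[Claim 2] Outside the same event, we have for all $n\le2^L$
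\[
D_n=\sum_{k\in\cR}X_k\Phi(n\theta_k)+O(\eps L^d\lambda),\qquad
\overline D_{2^L}=\Phi_*\sum_{k\in\cR}X_k+O(\eps L^d\lambda).
\]
\item[Claim 3] Let $2^{L-1}<N\le2^L$, and let $f$ be $\Phi$ or the constant $1$. Outside an event of probability $O_\eps(\lambda^{-5/4})$,
\[
\sum_{k\in\cR,\ X_k\le A_2}X_kf(N\theta_k)=\kappa(\log N)^d\lambda\int_0^1f+O(\eps L^d\lambda).
\]
\end{description}

\noindent\emph{Claim 1.}
Only $k$ with $\|k\|_\infty\le2^L$ occur. Each of the following statements fails with probability $O(\lambda^{-2})$.
\begin{enumerate}
\item[(i)] All $X_k$ are at most $A_3$.
\item[(ii)] The sum of the $X_k\in[1,A_3]$ with $k$ singular is at most $L^d$.
\item[(iii)] For all $A\ge1$, there are $O(L^d/A+\lambda^2)$ regular $k$ with $X_k\ge A$.
\item[(iv)] We have $\sup_x|S_a(\alpha,x)|\le\eps L^d$ whenever $2^a<A_0$.
\item[(v)] The sum of the $X_k\le A_3$ with $k\in\cR\setminus\cR'$ is at most $L^d$.
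\end{enumerate}
Statement (i) is a union bound, and the sum in (ii) has mean $O(L^{d-1}\lambda)$. For (iii), apply Lemma \ref{lem:mom}(c) and Chebyshev's inequality to each power of two $A\le L^d\lambda^{-2}$; each fails with probability $O(A/L^d)$. Statement (iv) follows from Proposition \ref{prop:cancel}.

For (v), the $k$ which violate one of the two size conditions lie in $O(\lambda L^{d-1})$ cells. They contribute $O(\lambda^2L^{d-1})$ to the mean. For a given $k$, the $k'$ with a forbidden ratio also lie in $O(\lambda L^{d-1})$ cells. Apply Lemma \ref{lem:mom}(b) to each of the $O(\lambda)$ dyadic ranges of $X_k$. The remaining contribution to the mean is then $\ll\lambda L^d\cdot\lambda L^{d-1}/A_1=L^d\lambda^{-8}$, and Markov's inequality gives (v).

Assume (i)--(v). The two bounds for sums of $X_k$ follow at once. The error term in Lemma \ref{lem:exp} is $O(L^d)$. So is the contribution of the singular $k$ to the main term, since $|\widehat{\1_B}(k)|\le1/H(k)$ and only $X_k\ge1$ occurs. For regular $k$, write
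\[
\beta(y)=\sum_{1\le2^a<A_0}\gamma(2^ay)+\beta(A_0y).
\]
We have $e(n\theta_k)=e(\ip k{n\alpha})$. Hence the term with index $a$ gives $(2\pi i)^{-d-1}$ times a signed sum of $2^{d+1}$ values of $S_a(\alpha,\cdot)$. By (iv), these terms contribute $O(\eps L^d\lambda)$. What remains is
\[
\sum_{k\text{ regular}}\omega(k)\,\widehat{\1_B}(k)\frac{e(n\theta_k)-1}{2\pi i\theta_k},\qquad
\omega(k):=\sum_{t\in\cT}\beta_t(k)\beta(2^{|t|}A_0\theta_k)\in[0,1].
\]
The weight $\omega(k)$ vanishes unless $X_k\ge A_0$ and $H(k)\le2^L$. It equals $1$ if $X_k\ge4\cdot8^dA_0$ and $H(k)<8^{-d}2^L$.

The harmonics of a reduced $k$ contribute $O(X_k)$. By (iii), the reduced $k$ with $A_0\le X_k<A_1$ therefore contribute $O(L^d\log\lambda)$. Those in $\cR\setminus\cR'$ contribute $O(L^d)$. If $k\in\cR'$ and $0<|m|\le\lambda^{10/d}$, then $mk$ is a harmonic with $\omega(mk)=1$. So the harmonics of $k$ contribute
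\[
\frac{F(n\theta_k;kx,ky)}{k_1\cdots k_d\,\theta_k}+O(X_k\lambda^{-10}).
\]
Summing over $\cR'$ proves Claim 1.

\smallskip
\noindent\emph{Claim 2.}
The upper bounds are immediate from Claim 1. For the lower bounds we use the following fact. If $q_1\ge L$ and $q_{i+1}\ge Lq_i$ for a finite sequence of reals, and if $z_i\in\T$ are arbitrary, then every closed interval of length $1/4$ contains a point $x$ with $\|q_ix-z_i\|\le2/L$ for all $i$. Indeed, start at the left endpoint, and at step $i$ move to the right by less than $1/q_i$ so that $q_ix\equiv z_i$.

Fix $n$. For each $k\in\cR'$ choose $(\xi,\eta)$ such that
\[
\frac{F(n\theta_k;\xi,\eta)}{k_1\cdots k_d\,\theta_k}=X_k\Phi(n\theta_k).
\]
For each $j$, the fact applies to the numbers $|k_j|$, $k\in\cR'$. It gives $x_j\in[0,1/4]$ and $y_j\in[1/2,3/4]$ such that every $(kx,ky)$ is within $O(1/L)$ of its target. Since $F$ is Lipschitz, the total loss is $O(L^{d-1}\lambda^4)$. This proves the formula for $D_n$.

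By (i) and the definition of $\cR'$, the fact also applies to the numbers $2^L|\theta_k|$, $k\in\cR'$. Moreover, $|\theta_k|\le1/L$, so we may round $2^Lx$ to an integer. We conclude that
\begin{equation}\label{eq:time}
\parbox{0.8\textwidth}{for any targets $z_k\in\T$ there is an integer $n\in[2^{L-1},2^L]$ with $\|n\theta_k-z_k\|\ll1/L$ for all $k\in\cR'$.}
\end{equation}
Taking all $z_k$ to be a maximum point of $\Phi$ proves the formula for $\overline D_{2^L}$.

\smallskip
\noindent\emph{Claim 3.}
By Lemma \ref{lem:mom}(a), the mean of the sum is
\[
\sum_{k\in\cK(2^L)}\frac{\rho(k)}{H(k)}\int_{1/A_2\le H(k)|\theta|\le1/A_1}f(N\theta)\frac{d\theta}{|\theta|}.
\]
If $H(k)\le N/A_2$, then the integral is $2\log(A_2/A_1)\int_0^1f+O(1)$. The other $k$ contribute $O(\lambda^2L^{d-1})$. Since $\log(A_2/A_1)=\lambda+O(\log\lambda)$, the mean is as claimed. By Lemma \ref{lem:mom}(c), the terms with $A\le X_k<2A$ have standard deviation $O((AL^d)^{1/2})$. So the whole sum has variance $O(A_2L^d)$, and Chebyshev's inequality proves Claim 3.

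\smallskip
We can now prove the theorems. By Lemma \ref{lem:mom}, the probability that some $k\in\cR$ has $X_k>A_2$ is $O(\lambda^{-3/4})$. The probability that two of them do is $O(\lambda^{-3/2})$. Take $L=\lceil\log_2N\rceil$, so that $\lambda\sim\log\log N$. Claims 2 and 3 give the first limit in Theorem \ref{thm:weak}. They give the second along powers of $2$, and monotonicity extends it to all $N$.

Next let $L_i:=\lfloor(1+\eps)^i\rfloor$. Along this sequence $\lambda^{-5/4}$ is summable. So for almost every $\alpha$ and all large $i$, Claim 2 and Claim 3 (with $f=1$) hold for $L=L_i$, and at most one $k\in\cR$ has $X_k>A_2$. Let $2^{L_{i-1}}<N\le2^{L_i}$. Using $L_{i-1}$, we obtain
\[
\overline D_N\ge(\kappa\Phi_*-O(\eps))(\log N)^d\log\log N .
\]
For the upper bound use $L_i$ and the formula for $D_n$ with $n\le N$. The exceptional $k$ contributes at most $\Phi_*Y_N$ if $H(k)\le N$. Otherwise it contributes $\ll X_kn|\theta_k|=n/H(k)\le1$. Hence
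\[
\overline D_N\le(\kappa\Phi_*+O(\eps))(\log N)^d\log\log N+\Phi_*Y_N .
\]
Letting $\eps\to0$ along a sequence proves the first assertion of Theorem \ref{thm:EP}. By Lemma \ref{lem:mom}(a), $Y_N/((\log N)^d\log\log N)$ tends to zero in measure, and hence almost everywhere along a subsequence. This gives the second assertion.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:Fr}]
Apply Proposition \ref{prop:Poi} with $f_k(y,\psi)=-\min(1,L(1-|y|))$ for $|y|\le1$. The product $\prod(1+h_k)$ equals $\1_{\{Y_N\le A\}}$ unless some $k$ with $H(k)\le N$ is singular with $X_k>A$, or satisfies $1-1/L\le A/X_k\le1$. This has probability $O(L^{d-1}/A)$. With Lemma \ref{lem:mom}(a), we obtain
\begin{equation}\label{eq:Fr}
\P(E\cap\{Y_N\le A\})=\P(E)\exp\bigl(-\kappa(\log N)^d/A\bigr)+O\bigl(L^{-1/2}+s_0^d/A\bigr).
\end{equation}
Every box is an allowed event $E$, and linear combinations of indicator functions of boxes are dense in $L^1$. This proves the Fr\'echet law.

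For the second assertion we follow the Borel--Cantelli scheme of \cite{Ph}. Fix $r>1$, and write $N_i=2^{L_i}$ and $E_i:=\{Y_{N_i}\le T_i\}$. First take
\[
L_i=\lfloor r^i\rfloor,\qquad T_i=\frac{\kappa(\log N_i)^d}{r\log\log L_i}.
\]
By \eqref{eq:Fr}, $\P(E_i)=(\log L_i)^{-r}+O(L_i^{-1/2})$ is summable. Since $Y_N$ is monotone, the lower limit is almost everywhere at least $\kappa r^{-d-1}$.

Now take
\[
L_i=\lceil\exp(i^r)\rceil,\qquad T_i=\frac{r\kappa(\log N_i)^d}{\log\log L_i}.
\]
Then $\P(E_i)\sim1/i$. For large $i$, the function $\1_{E_i}$ has at most $\sum_{H(k)\le N_i}2|k_1|\le N_i^3$ jumps in the variable $\alpha_1$. So \eqref{eq:Fr} applies to $E=E_i$ with $s_0=3L_i$. For $i<j$ it gives
\[
|\P(E_i\cap E_j)-\P(E_i)\P(E_j)|\ll L_j^{-1/2}+(L_{j-1}/L_j)^d\log j .
\]
This is summable over all pairs $i<j$. Thus the variance of $\sum_{i\le n}\1_{E_i}$ exceeds its mean by at most a constant. By Chebyshev's inequality, infinitely many $E_i$ occur almost surely, and the lower limit is at most $r\kappa$. Finally, let $r\to1$.
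\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:C}]
Let $\Delta_N$ be the numerator in the theorem. As in \cite{DF}, we first reduce it to the largest resonances. Fix a small $\eps>0$, and put $L=\lceil\log_2N\rceil$ and $A:=\eps(\log N)^d$. Choose an even Lipschitz function $\chi$ with values in $[0,1]$, supported in $\{\eps^2/2\le|y|\le1\}$ and equal to $1$ on $\{\eps^2\le|y|\le1/2\}$. Let $F_k(\psi):=F(\psi;-kx,ku-kx)$ and
\[
S:=\sum_{k\in\cK(N)\text{ reduced}}\chi(AH(k)\theta_k)\frac{F_k(N\theta_k)}{k_1\cdots k_d\,\theta_k}.
\]

As a function of $x$, $\Delta_N$ has mean zero and Fourier coefficients
\[
\widehat{\1_B}(k)\Bigl(\frac{e(N\theta_k)-1}{2\pi i\theta_k}+O(1)\Bigr),\qquad k\ne0 .
\]
The terms $O(1)$ contribute $O(1)$ in $L^2(dx)$. In the series for $F_k$, the terms with $|m\theta_k|\ge1/2$ contribute $\ll\sum_kX_k|\theta_k|^2\ll\sum_kH(k)^{-2}\ll1$ to $S$.

With probability $1-O(\eps)-o(1)$, we have $Y_N\le A\eps^{-2}$, and no singular $k$ with $H(k)\le N$ has $X_k>2A$. In that case the remaining coefficients of $\Delta_N$ and $S$ agree at every $k$ with $H(k)\le N$ and $X_k>2A$. At the other $k$ both are $O(\min(X_k,N/H(k)))$. The expected sum of their squares is
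\[
\ll\sum_{H(k)\le N}\frac A{H(k)}+\sum_{H(k)>N}\frac N{H(k)^2}\ll\eps L^{2d}+L^{d-1}.
\]
Hence $|\Delta_N-S|\le\eps^{1/3}(\log N)^d$ with probability $1-O(\eps^{1/3})-o(1)$.

Fix $x$ and $\tau\in\R$, and apply Proposition \ref{prop:Poi} with
\[
f_k(y,\psi)=\exp\bigl(\pm i\tau\eps\chi(y)F_k(\psi)/y\bigr)-1,
\]
the sign being that of $k_1\cdots k_d$. The imaginary part is odd in $y$, and $\int_\R(\cos(c/z)-1)\,dz=-\pi|c|$. Therefore
\[
\iint f_k=-\eps\pi|\tau|\int_0^1|F_k|+O_\tau(\eps^2).
\]
For fixed $x$, the characteristic function of $S/(\log N)^d$ at $\tau$ is thus
\[
\exp(-\sigma_N(x)|\tau|)+O_\tau(\eps)+o(1),\qquad
\sigma_N(x):=\frac\pi{(\log N)^d}\sum_{k\in\cK(N)}\frac{\rho(k)}{H(k)}\int_0^1|F_k| .
\]
It remains to show that, for almost every $x$, the limit
\begin{equation}\label{eq:sigma}
\sigma(B):=\lim_{N\to\infty}\sigma_N(x)
\end{equation}
exists, is independent of $x$ and is positive. Integrating over $x$ and letting $\eps\to0$ then completes the proof.

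The integral $\int|F_k|$ is a continuous function of $(\ip kx,ku)\in\T\times\T^d$. Give $k\in\cK(N)$ a probability proportional to $\rho(k)/H(k)$. If $qz\ne0$ in $\T^d$, then the inner sum in \eqref{eq:mob} is $O_{qz}(L^{d-1})$, as one sees by summing first over a coordinate with $qz_j\ne0$. So all Fourier coefficients of the law of $(\ip kx,ku)$ converge, and they tend to zero when the corresponding $z$ has infinite order.

For almost every $x$, the limit law is therefore the product of Lebesgue measure on $\T$ with a measure on $\T^d$ depending only on $u$. Under the latter measure, the coordinates with $u_j$ irrational are uniformly distributed. Let $q_0$ be a common denominator of the rational $u_j$. By M\"obius inversion, the class $k\equiv(1,\dots,1)\bmod q_0$ has positive limiting probability. So with positive probability no coordinate vanishes in the limit. In that case the terms $m=\pm1$ of $F$ are non-zero, and $\int|F|\,d\psi>0$. Hence $\sigma(B)>0$.
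\end{proof}

\begin{proof}[Proof of Corollary \ref{cor}]
Statement (i) in the proof of Claim 1, applied along $L=2^i$, gives $Y_N\ll(\log N)^d(\log\log N)^2$ almost everywhere for large $N$. Together with Theorems \ref{thm:EP} and \ref{thm:Fr}, this proves the two limits.

Along the same sequence, the conclusions of Claims 1 and 2 hold almost surely for all large $i$. Apply \eqref{eq:time} with all $z_k=0$. Since $\Phi(0)=0$, we obtain $n\in[2^{L-1},2^L]$ with $D_n\ll\eps L^d\lambda$. As $\eps$ is arbitrary, the lower limit is zero.
\end{proof}

\end{document}
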